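\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
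\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Brinkman's law beyond the leading order\\ and the permeability of dilute random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Stokes flow in $\RR^3$ through a random array of fixed obstacles with small number density $n$. We prove that the averaged velocity obeys a Brinkman law up to a relative error $O(n)$, uniformly in the force, and that this error is optimal. The friction matrix is explicit and consists of terms of order $n$, $n^{3/2}$ and $n^2\log n$. For balls of radius $a$ and volume fraction $\phi$, the inverse permeability is
\[
\frac{9\phi}{2a^2}\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi+O(\phi)\Big),
\]
as predicted by Brinkman in 1947 and Childress in 1972. The result covers obstacles of random size and shape, and both overlapping and hard-core arrays.
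\end{abstract}

\tableofcontents

\section{Introduction}

A viscous fluid passing through many small fixed obstacles feels them, on large scales, as a friction. A standard model is the perforated space
\begin{equation}\label{dom}
\Omega_\eps=\RR^3\setminus\bigcup_i\overline{B_{\eps^\alpha r_i}(\eps z_i)},\qquad \alpha>1,
\end{equation}
where the $z_i$ form a Poisson process of intensity $\lambda$ and the radii $r_i$ are independent and identically distributed. The fluid solves
\begin{equation}\label{stokes}
-\Delta u_\eps+\nabla p_\eps=f,\quad \dv u_\eps=0\quad\text{in }\Omega_\eps,\qquad u_\eps=0\quad\text{on }\partial\Omega_\eps .
\end{equation}
In the critical case $\alpha=3$, the limit $\eps\to0$ is Brinkman's law
\begin{equation}\label{brinkman}
-\Delta U+mU+\nabla P=f,\qquad \dv U=0,
\end{equation}
with $m=6\pi\lambda\langle r\rangle$. For $\alpha<3$ the friction dominates, and a rescaled velocity obeys Darcy's law. Bella, Lemming, Marziani and Oschmann \cite{BLMO} recently obtained a Brinkman term for such random holes from the compressible Navier--Stokes equations at low Mach number. In all these limits the friction is the sum of the drags that the obstacles would feel if each were alone.

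Brinkman \cite{Br} introduced \eqref{brinkman} in order to go past this approximation and compute how the obstacles change each other's drag. A direct expansion in the density fails, because the disturbance of one obstacle decays like $|x|^{-1}$ and the pair contribution diverges. Brinkman placed a test sphere in the medium \eqref{brinkman} and determined $m$ self-consistently. For balls of radius $a$ and small volume fraction $\phi$, this line of thought leads to the inverse permeability
\begin{equation}\label{BC}
m=\frac{9\phi}{2a^2}\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi+O(\phi)\Big).
\end{equation}
The square root is due to Brinkman, and the logarithm to Childress \cite{Ch}; see also Howells \cite{Ho} and Hinch \cite{Hi}, and Tam \cite{Ta} for unequal radii. These derivations are formal. We are not aware of a proof of any term of \eqref{BC} beyond the first. Our main result gives one, and can be summarized as follows.

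\begin{thm}[See Theorem \ref{main} and Section \ref{sec:appl}]
Consider a Poisson array of equal balls, or a hard-sphere array, with small volume fraction $\phi$. For every force $f\in L^2(\RR^3)$, the expectation of the Stokes velocity agrees with the solution of \eqref{brinkman}, with $m$ given by the three explicit terms in \eqref{BC}, up to a relative error $O(\phi)$ in the energy norm. In particular, the Darcy permeability satisfies \eqref{BC}. A corresponding formula holds for obstacles of random size and shape.
\end{thm}

The estimate is uniform in $f$, so it holds on all length scales at once. It covers Darcy's law at fixed $\phi$ and every scaling $\alpha>1$ in \eqref{dom}. For $\alpha=3$ it identifies $\EE u_\eps$ up to $O(\eps^6)$, and shows that the usual Brinkman law has a bias of order $\eps^3$.

\medskip
\noindent\textbf{State of the art.}
Following the scalar theory of Cioranescu and Murat \cite{CM}, Allaire \cite{Al} derived the laws of Brinkman and Darcy for periodic holes. In \cite{Al2} he computed the leading order of the periodic permeability at small volume fraction. The next term for periodic arrays is of relative order $\phi^{1/3}$ \cite{Ha}, so the corrections in \eqref{BC} are an effect of disorder.

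For non-periodic and random holes of critical size, Brinkman's law was derived in \cite{Ru,DGR,GH,CH}, and for compressible fluids at low Mach number in \cite{BO,BLMO}. Darcy's law in random media was obtained by Beliaev and Kozlov \cite{BK} at fixed volume fraction and by Giunti \cite{Gi} for dilute Poisson holes. Variational bounds on the permeability can be found in \cite{RT}. The closest quantitative result is that of H\"ofer and Jansen \cite{HJ}, who found the convergence rate and the Gaussian fluctuations in the critical case; see \cite{FOT} for the Laplacian. These fluctuations have size $\eps^{3/2}$ and mean zero, and the corrections in \eqref{BC} lie below them. Dilute expansions are rigorously known for the effective viscosity of force-free suspensions \cite{DG}, where the interaction decays like $|x|^{-3}$.

\medskip
\noindent\textbf{Method.}
From \cite{Ch,Ho,Hi} we take the idea of expanding around the screened Green's function of \eqref{brinkman}. We implement it with multiple integrals with respect to the compensated Poisson process, for which the divergent terms cancel exactly, and we stop at the second order. The remainder is controlled by an energy identity in the spirit of Prager and Synge \cite{PS}, in which the error enters quadratically. The only information needed on the true solution is a Poincar\'e inequality at the screening length $n^{-1/2}$.

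We treat the steady incompressible problem in the whole space, with obstacles of bounded size. The coefficient of the $O(\phi)$ term in \eqref{BC} is not determined here.

\paragraph{Organization of the paper.}
Section \ref{sec:set} contains the setting and the main result, Theorem \ref{main}, which is proved in Section \ref{sec:proof}. In Section \ref{sec:appl} we apply it to specific arrays, to Darcy's law, and to the domains \eqref{dom}.

\paragraph{Notation.}
\begin{enumerate}[label=$(\alph*)$,itemsep=0pt]
\item $(\cdot,\cdot)$ and $\|\cdot\|$ are the scalar product and the norm of $L^2(\RR^3)$, and $B_s=B_s(0)$.
\item $H^1_\sigma$ is the space of solenoidal fields in $H^1(\RR^3;\RR^3)$, and $\dot H^1_\sigma$ the space of solenoidal fields in $L^6$ with gradient in $L^2$.
\item $\en{\psi}^2=\|\nabla\psi\|^2+n\|\psi\|^2$ and $\|\psi\|_{(x)}=\|\psi\|_{H^1(B_2(x))}$.
\item $\Pi_q$ is the orthogonal projection onto $q^\perp$, and $\Phi(x)=\frac1{8\pi}\big(\frac{I}{|x|}+\frac{x\otimes x}{|x|^3}\big)$ is the Oseen tensor.
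\item Constants in $\lesssim$ and $O(\cdot)$ depend only on the numbers $r_0$ and $\Lambda$ fixed below. The density $n$ is always small in terms of these numbers.
\end{enumerate}

\section{Setting of the problem and main result}\label{sec:set}

We measure lengths in units of the obstacle size, and fix $r_0\in(0,1]$ and $\Lambda\ge0$.

\subsection{Grains and their resistance}

A \emph{grain} is a compact set $S$ with $\overline{B_{r_0}}\subset S\subset\overline{B_1}$. For $e\in\RR^3$, let $\Phi_Se$ minimize $\|\nabla\psi\|$ among all $\psi\in\dot H^1_\sigma$ with $\psi=e$ a.e.\ on $S$. The symmetric \emph{resistance matrix} $\cR_S$ is defined by
\[
e\cdot\cR_Se'=(\nabla\Phi_Se,\nabla\Phi_Se').
\]
A ball of radius $r$ has $\cR_S=6\pi rI$. Hence $6\pi r_0I\le\cR_S\le6\pi I$ for every grain.

Fix a bounded linear operator $\cX$ from $H^1(B_2;\RR^3)$ to the solenoidal fields in $H^1_0(B_2;\RR^3)$, such that $\cX\psi=\psi$ in $B_1$ whenever $\dv\psi=0$. To obtain one, project onto the solenoidal fields, multiply by a cut-off, and correct the divergence in $B_2\setminus B_1$ with the Bogovski\u{\i} operator \cite[Section III.3]{Ga}. The \emph{force} $\psi[S]\in\RR^3$ exerted on $S$ by an incident flow $\psi$ is defined by
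\[
e\cdot\psi[S]=(\nabla\Phi_Se,\nabla\cX\psi).
\]
By minimality, $\nabla\Phi_Se$ is orthogonal to the gradient of every field in $\dot H^1_\sigma$ that vanishes on $S$. Therefore $e\cdot\psi[S]=(\nabla\Phi_Se,\nabla\psi)$ for $\psi\in\dot H^1_\sigma$, and
\begin{equation}\label{force}
|\psi[S]|\lesssim\|\psi\|_{(0)},\qquad e[S]=\cR_Se\ \text{ for constant }e,\qquad \psi[S]=0\ \text{ if }\dv\psi=0\text{ and }\psi|_S=0 .
\end{equation}

Let $\nu$ be a probability distribution on grains, and write $\langle\cdot\rangle$ for the $\nu$-average. We define the symmetric matrices
\begin{align*}
\sG&=\frac1{16\pi^2}\int_{\mathbb S^2}\big(\Pi_\theta\langle\cR\rangle\Pi_\theta\big)^{1/2}\dd\mathcal H^2(\theta),\\
\sB&=\int_{\mathbb S^2}\iint\cR_{S'}\Phi(\theta)\cR_S\Phi(\theta)\cR_{S'}\Phi(\theta)\cR_S\ \nu(\mathrm dS)\,\nu(\mathrm dS')\dd\mathcal H^2(\theta),
\end{align*}
and the \emph{friction matrix}
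\begin{equation}\label{M}
\sM=n\langle\cR\rangle+n^{3/2}\langle\cR\,\sG\,\cR\rangle+\tfrac12\,n^2\log n\;\sB .
\end{equation}
For a matrix $E$, let $\sC E=\langle(x\mapsto Ex)[S]\rangle$ be the mean force exerted by the linear flow $Ex$, and set
\[
\fc(w,\psi)=(\sC\nabla w,\psi)+(w,\sC\nabla\psi).
\]
An integration by parts gives $|\fc(w,\psi)|\lesssim\|w\|\|\nabla\psi\|$. If $S$ and $-S$ have the same distribution, as for centred balls, then $\fc$ vanishes on solenoidal fields.

\subsection{Admissible domains and the main result}

Let $\cP$ be a Poisson process of points $y=(x_y,S_y,\omega_y)$ with intensity measure $\mu=n\dd x\,\nu(\mathrm dS)\dd\omega$. Here $x_y\in\RR^3$ is the centre, $S_y$ is the grain, and $\omega_y\in[0,1]$ is an auxiliary label. We write $\cR_y=\cR_{S_y}$, $\Phi_y=\Phi_{S_y}(\cdot-x_y)$ and $\psi[y]=\psi(x_y+\cdot)[S_y]$.

\begin{defin}[Admissible obstacles]\label{adm}
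A point $y\in\cP$ is \emph{exceptional} if $\omega_y<\Lambda n$, or if another centre lies at distance at most $4$ from $x_y$. Let $\cP_{\rm ex}$ be the set of exceptional points. A random closed set $\cO$ is \emph{admissible} if
\[
\bigcup_{y\in\cP\setminus\cP_{\rm ex}}(x_y+S_y)\ \subset\ \cO\ \subset\ \bigcup_{y\in\cP}(x_y+S_y).
\]
\end{defin}

Thus the exceptional grains may be kept or removed by any rule, which may involve further randomness.

\begin{defin}[Weak solution]
Let $\cV_0=\{z\in H^1_\sigma: z=0\text{ a.e.\ on }\cO\}$, and let $\cV$ be its closure in $\dot H^1_\sigma$. For a deterministic $f\in L^2(\RR^3;\RR^3)$, the \emph{Stokes velocity} is the field $u\in\cV$ such that $(\nabla u,\nabla z)=(f,z)$ for all $z\in\cV$.
\end{defin}

We shall see after Lemma \ref{poinc} that $u$ exists, is unique, and satisfies $\EE u\in H^1_\sigma$.

\begin{defin}[Effective velocity]
The \emph{effective velocity} is the field $U\in H^1_\sigma$ such that
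\begin{equation}\label{eff}
\fa(U,\psi):=(\nabla U,\nabla\psi)+(\sM U,\psi)+n\,\fc(U,\psi)=(f,\psi)\qquad\text{for all }\psi\in H^1_\sigma .
\end{equation}
\end{defin}

For small $n$, the form $\fa$ is a scalar product whose norm is equivalent to $\en{\cdot}$. When $\fc=0$, equation \eqref{eff} is Brinkman's law with friction $\sM$.

\begin{thm}\label{main}
There are $n_0>0$ and $C<\infty$, depending only on $r_0$ and $\Lambda$, with the following property. For all $n\le n_0$, every grain distribution $\nu$, every admissible $\cO$ and every $f\in L^2(\RR^3;\RR^3)$,
\begin{equation}\label{mainest}
\en{\EE u-U}\le C\,n\,\en{U}.
\end{equation}
\end{thm}

\begin{rmk}[Optimality]
The factor $n$ cannot be improved by any other choice of constant lower-order coefficients in \eqref{eff}. Take $f=-\Delta V$ with $V\in H^2\cap H^1_\sigma$. Since $\nabla u=0$ a.e.\ on $\cO$, we have $(f,u)\le\|\nabla V\|^2_{L^2(\RR^3\setminus\cO)}$, and hence $\EE(f,u)\le(1-cn)\|\nabla V\|^2$ with $c>0$. On the other hand, $(f,U)/\|\nabla V\|^2\to1$ when the frequencies of $V$ tend to infinity.
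\end{rmk}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

After two preparatory subsections we construct an approximate solution. Proposition \ref{prop1} shows that it is close to $u$, and Proposition \ref{prop2} computes its energy. Throughout, we set
\[
M_0=n\langle\cR\rangle,\qquad M_1=M_0+n^{3/2}\langle\cR\,\sG\,\cR\rangle,\qquad M_2=\sM-M_1,
\]
and
\[
b=\|U\|_{H^1},\qquad \cE=n\en{U}^2 .
\]
Note that $n^2b^2\le\cE$. The weight $a(x)=(1+|x|)^{-1}(1+n|x|^2)^{-1}$ satisfies
\begin{equation}\label{aint}
\int a^2+\int|x|\,a^3\lesssim n^{-1/2},\qquad \int a^3\lesssim|\log n|,\qquad \int a^4+\int\frac{a^3}{1+|x|}+\int\frac{a^2}{1+|x|^2}\lesssim1 .
\end{equation}

\subsection{The screened flow around one grain}

Let $G$ be the fundamental solution of Brinkman's equation with friction $M_0$, so that
\[
\widehat G(q)=(|q|^2+\Pi_qM_0\Pi_q)^{-1}\Pi_q .
\]
It is even and symmetric. Set $\Theta_y=\cR_y^{-1}+\sqrt n\,\sG$. Define the matrix field $G_y$, with columns in $H^1_\sigma$, by
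\begin{equation}\label{Gy}
(\nabla G_ye,\nabla\psi)+(M_0G_ye,\psi)=\Theta_ye\cdot\psi[y]\qquad\text{for all }\psi\in H^1_\sigma ,
\end{equation}
and the interaction matrix by $A(y,y')e=(G_{y'}e)[y]$.

\begin{lem}\label{kern}
The following estimates hold.
\begin{enumerate}[label=\rm(\roman*)]
\item $\|\nabla G_y\|\lesssim1$, $\ \|G_y\|_{(x)}\lesssim a(x-x_y)$, and $|A(y,y')|\lesssim a(x_y-x_{y'})$.
\item The field $E_y=G_y+(I-\Phi_y)\Theta_y-\cR_y^{-1}$ satisfies $\|E_y\|_{(x_y)}\lesssim n$.
\item If $x=x_y-x_{y'}$ and $|x|\ge10$, then $|G(x)|\lesssim a(x)$, $\ |G(x)-\Phi(x)|\lesssim\sqrt n$, and
\[
|A(y,y')-\cR_yG(x)|\lesssim\big(|x|^{-1}+\sqrt n\big)a(x).
\]
\item $|\fc(G_ye,G_ye)|\lesssim|e|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: The fundamental solution.}
Let $H=\Phi-G$. For every multi-index $\gamma$,
\[
|\partial^\gamma\widehat G|\lesssim_\gamma\frac{|q|^{-|\gamma|}}{|q|^2+n},\qquad |\partial^\gamma\widehat H|\lesssim_\gamma\frac{n|q|^{-2-|\gamma|}}{|q|^2+n}.
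\]
Consequently the Littlewood--Paley pieces with frequencies $|q|\sim2^k$ satisfy, for $j\le2$,
\[
|\nabla^jG_k(x)|\lesssim\frac{2^{k(3+j)}}{4^k+n}(1+2^k|x|)^{-10},\qquad |\nabla^jH_k(x)|\lesssim n\,2^{k(j-1)}(1+2^k|x|)^{-10}.
\]
The $H_k$ are even, so also $|\nabla H_k(x)|\lesssim n2^k|x|$. Summation over $k$ gives
\begin{equation}\label{GH}
|\nabla^jG(x)|\lesssim\frac{|x|^{-1-j}}{1+n|x|^2}\quad(j\le2),\qquad |\nabla H|\lesssim n,\qquad |\nabla^2H(x)|\lesssim\frac n{|x|}.
\end{equation}
Moreover $|H|\lesssim\int|\widehat H|\lesssim\sqrt n$. In polar coordinates, the formula $\int_0^\infty\frac{m}{s^2+m}\dd s=\frac\pi2\sqrt m$, applied to the eigenvalues of $\Pi_\theta M_0\Pi_\theta$, yields $H(0)=\sqrt n\,\sG$.

\smallskip
\textbf{Step 2: The field $G_y$.}
Let $x_y=0$, and define the matrix distribution $t$ by $(te,\psi)=e\cdot\psi[y]$. It is bounded on $H^1(B_2)$ and has integral $\cR_y$. We have $\Phi_y=\Phi*t$ and $G_y=(G*t)\Theta_y$. By \eqref{GH}, $\|H-H(0)\|_{H^2(B_4)}\lesssim n$. Therefore
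\[
G_y=\big(\Phi_y-\sqrt n\,\sG\cR_y\big)\Theta_y+O(n)\qquad\text{in }H^1(B_2).
\]
Since $(I-\sqrt n\,\sG\cR_y)\Theta_y=\cR_y^{-1}-n\,\sG\cR_y\sG$, this proves (ii).

Testing \eqref{Gy} with $G_ye$ and using Sobolev's inequality, we get $\|\nabla G_y\|+\|G_y\|_{L^6}\lesssim1$. For $|x|\ge5$ and $j=0,1$, we expand $G(x-\cdot)$ around the origin and find
\begin{equation}\label{far}
|\nabla^jG_y(x)-\nabla^jG(x)\cR_y\Theta_y|\lesssim|x|^{-1-j}a(x).
\end{equation}
Together with \eqref{force} and $\cR_y\Theta_y=I+O(\sqrt n)$, this gives (i) and (iii).

For (iv), the contribution of $B_5$ is $O(|e|^2)$. Outside $B_5$ we insert \eqref{far}. The leading term is the product of the even function $G$ with the odd function $\nabla G$, so its integral vanishes. The remaining terms are bounded by $|e|^2\int_{|x|>5}a^2|x|^{-2}\lesssim|e|^2$.
\end{proof}

The next lemma compares the mean force of the grains with the coefficients of \eqref{eff}.

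\begin{lem}\label{mean}
For $w,\psi\in H^1_\sigma$, the form
\[
\fd(w,\psi)=\int\Theta_yw[y]\cdot\psi[y]\,\mu(\mathrm dy)-(M_1w,\psi)-n\,\fc(w,\psi)
\]
satisfies $|\fd(w,\psi)|\lesssim n\en{w}\,\|\nabla\psi\|$.
\end{lem}

\begin{proof}
For a fixed grain $S$, the map $w\mapsto w[(\cdot,S)]$ is the Fourier multiplier $s_S(q)v=(e^{iq\cdot x}v)[S]$. By \eqref{force}, $|s_S(q)|\lesssim1+|q|$, and
\[
s_S(q)=\cR_S+iC_S(q)+O(|q|^2),\qquad\text{where } C_S(q)v=((q\cdot x)v)[S].
\]
The integral in $\fd$ has the symbol $n\langle s^*\Theta s\rangle$. Since $n\langle\cR\Theta\cR\rangle=M_1$ and $\cR\Theta=I+O(\sqrt n)$, this symbol equals
\[
M_1+in\langle C(q)-C(q)^T\rangle+O\big(n^{3/2}|q|+n|q|^2\big)
\]
for all $q$. The second term is the symbol of $n\fc$, and Plancherel's theorem concludes the proof.
\end{proof}

\subsection{Estimates for the Poisson process}

For a function $F$ of $\cP$, we write $F^{+Y}$ for its value after adding a finite set $Y$ of points, and $F^{-y}$ for its value after removing $y\in\cP$. We use the following facts from \cite[Chapters 4, 12 and 18]{LP}.

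\emph{Mecke's formula} states that
\[
\EE\sum_{y\in\cP}F(y,\cP)=\int\EE F(y,\cP\cup\{y\})\,\mu(\mathrm dy),
\]
and likewise for sums over pairs of distinct points. The \emph{Poincar\'e inequality} states that
\[
\operatorname{Var}F\le\int\EE(F^{+y}-F)^2\,\mu(\mathrm dy).
\]
For a square integrable kernel $k$ of $j\in\{1,2\}$ variables with values in a Hilbert space, let $I_j(k)$ be its \emph{multiple integral} with respect to $\cP-\mu$. These integrals are centred, and integrals of different orders are orthogonal. The map $I_1$ is an isometry, and $\EE|I_2(k)|^2\le2\iint|k|^2\dd\mu\dd\mu$. Adding a point gives
\begin{equation}\label{add}
I_1(k)^{+y}=I_1(k)+k(y),\qquad I_2(k)^{+y}=I_2(k)+I_1\big(k(y,\cdot)+k(\cdot,y)\big).
\end{equation}
If $k$ is also integrable, then
\begin{equation}\label{path}
I_1(k)=\sum_{y\in\cP}k(y)-\int k\dd\mu,\qquad I_2(k)=\sum_{y\in\cP}I_1(k(y,\cdot))^{-y}-\int I_1(k(y,\cdot))\,\mu(\mathrm dy).
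\end{equation}

Our approximate solution is $\bar u=u_0+u_1+u_2$, where
\begin{equation}\label{ansatz}
u_0=U,\qquad u_1=-I_1\big(G_{y_1}U[y_1]\big),\qquad u_2=I_2\big(G_{y_1}A(y_1,y_2)U[y_2]\big).
\end{equation}
The kernels take values in $H^1_\sigma$. From $\int|U[y]|^2\mu(\mathrm dy)\lesssim nb^2$, Lemma \ref{kern}(i) and \eqref{aint}, we obtain
\begin{equation}\label{second}
\EE\|u_1\|^2\lesssim n^{1/2}b^2,\qquad \EE\|\nabla u_1\|^2\lesssim nb^2,\qquad \EE\|u_2\|^2\lesssim nb^2,\qquad \EE\|\nabla u_2\|^2\lesssim n^{3/2}b^2 .
\end{equation}
We also need a crude bound on fourth moments.

\begin{lem}\label{fourth}
Let $j\in\{0,1,2\}$ and $x'\in\RR^3$. Let $Y$ be a set of at most two points, and let $Y+x$ be its translate by $x$. Then
\[
\int_{\RR^3}\Big(\EE\big\|u_j^{+(Y+x)}\big\|_{(x+x')}^4\Big)^{1/2}\dd x\lesssim b^2 .
\]
\end{lem}

\begin{proof}
Write $|X|_4=(\EE|X|^4)^{1/4}$ and $D_yX=X^{+y}-X$. As in \cite{LPS}, we apply the Poincar\'e inequality to $|X|^2$. If $|X|_4<\infty$, this gives
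\[
|X|_4^2\lesssim\EE|X|^2+\int|D_yX|_4^2\,\mu(\mathrm dy)+\Big(\int|D_yX|_4^4\,\mu(\mathrm dy)\Big)^{1/2}.
\]
Suppose that $|k(y_1,\dots,y_j)|\le c(z_1,\dots,z_j)$ whenever $x_{y_l}\in z_l+[0,1)^3$ with $z_l\in\mathbb Z^3$. Then \eqref{add} and induction on $j$ yield
\begin{equation}\label{hyper}
|I_j(k)|_4^2\lesssim n^{j/2}\sum_zc(z)^2 .
\end{equation}
Here one first treats bounded kernels with bounded support and then uses Fatou's lemma.

By \eqref{add}, $u_j^{+(Y+x)}$ is a sum of boundedly many multiple integrals, in which some of the variables $y_l$ are frozen at points of $Y+x$. In the norm $\|\cdot\|_{(x+x')}$, the kernel of $u_j$ is bounded by a constant times
\[
\|U\|_{(x_j)}\prod_{l=1}^ja(x_{l-1}-x_l),\qquad x_0=x+x',\quad x_l=x_{y_l}.
\]
We apply \eqref{hyper}, shift all variables by $x$, and integrate in $x$. The factor $\|U\|_{(x_j)}$ produces $b^2$. If $y_l$ is frozen, we bound $a(x_{l-1}-x_l)$ by $1$. If $y_l$ is free, it produces a factor $n^{1/2}\int a^2\lesssim1$.
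\end{proof}

Next, tile $\RR^3$ with cubes $Q$ of side $\ell=n^{-1/2}$, and let $Q^*$ be the concentric cube of side $3\ell$. Let $N_Q$ be the number of exceptional centres in $Q$.

\begin{lem}\label{poinc}
There are functions $W_Q\ge1$ of $\cP$ such that, almost surely,
\begin{equation}\label{wp}
\sum_QW_Q^{-1}\Big(\|\nabla z\|^2_{L^2(Q^*)}+n\|z\|^2_{L^2(Q^*)}\Big)\lesssim\|\nabla z\|^2\qquad\text{for all }z\in\cV .
\end{equation}
Moreover, for every set $Y$ of at most two points,
\begin{equation}\label{WN}
\EE\big(W_Q^{+Y}-1\big)^4\lesssim n^4,\qquad \EE\big(N_Q^{+Y}\big)^4\lesssim1 .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: The weights.}
Divide each $Q$ into $k^3$ congruent cubes $D$, where $k=\lceil n^{-1/6}\rceil$. Call $D$ \emph{occupied} if it contains exactly one centre, this centre lies in the concentric cube of half the side, and its label is at least $\Lambda n$. The side of $D$ is comparable to $n^{-1/3}$. Hence these events are independent and have probability at least some $p_0>0$, and the point in an occupied cube is not exceptional.

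Call $Q$ \emph{good} if at least $p_0k^3/2$ of its subcubes are occupied. Let $m_Q$ be the smallest $m\ge1$ for which $Q+(m-1)\ell e_1$ is good, and set $W_Q=m_Q^3$. By Hoeffding's inequality,
\[
\mathbb P(m_Q>j)\le\exp(-cjn^{-1/2}).
\]
This remains true after adding two points, because they affect at most two subcubes. The first bound in \eqref{WN} follows.

The number of exceptional centres in a unit cube has $p$-th moment $O(n^2)$ for $1\le p\le4$. These numbers have a bounded range of dependence, and $Q$ is covered by $O(n^{-3/2})$ unit cubes. Splitting them into boundedly many independent families and using Rosenthal's inequality, we get $\EE N_Q^4\lesssim1$. Adding $Y$ increases $N_Q$ by at most $2$ plus the number of centres within distance $4$ of $Y$. This proves the second bound.

\smallskip
\textbf{Step 2: The inequality.}
Denote the averages of $z$ by $z_D$ and $z_Q$. If $D$ is occupied, then $z$ vanishes on a ball of radius $r_0$ in $D$, so that
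\[
|z_D|\lesssim\|z-z_D\|_{L^6(D)}\lesssim\|\nabla z\|_{L^2(D)}.
\]
Also $|z_Q-z_D|^2\le|D|^{-1}\|z-z_Q\|^2_{L^2(D)}$. We average over the occupied subcubes of a good cube $Q$ and use $k^3\ge\ell$, to find
\[
\ell|z_Q|^2\lesssim\|\nabla z\|^2_{L^2(Q)}.
\]
For adjacent cubes, $\ell|z_Q-z_{Q'}|^2\lesssim\|\nabla z\|^2_{L^2(Q^*)}$. Following the row from an arbitrary $Q$ to the first good cube, we obtain
\[
\|\nabla z\|^2_{L^2(Q^*)}+n\|z\|^2_{L^2(Q^*)}\lesssim m_Q\sum_{j=0}^{m_Q-1}\|\nabla z\|^2_{L^2((Q+j\ell e_1)^*)} .
\]
The cubes $Q$ whose rows contain a given cube have distinct values of $m_Q$. Dividing by $m_Q^3$ and summing over $Q$ therefore gives \eqref{wp}.
\end{proof}

By \eqref{wp}, every field $h$ satisfies
\begin{equation}\label{dual}
\int|h||z|\dd x\lesssim\Big(n^{-1}\sum_QW_Q\|h\|^2_{L^2(Q)}\Big)^{1/2}\|\nabla z\|\qquad\text{for all }z\in\cV .
\end{equation}
For deterministic $h\in L^2$, the bracket has expectation $O(n^{-1}\|h\|^2)$. Hence $u$ exists and is unique almost surely, and $\EE\|\nabla u\|^2\lesssim n^{-1}\|f\|^2$. Furthermore $\EE\int|h||u|\dd x\lesssim n^{-1}\|h\|\|f\|$, so that $\EE u\in H^1_\sigma$.

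\subsection{The approximate solution}

Set $w=U+u_1$ and $\xi_y=w^{-y}[y]$ for $y\in\cP$. The force that $\bar u$ exerts on the grains is the functional
\[
g(\psi)=\sum_{y\in\cP}\Theta_y\xi_y\cdot\psi[y].
\]
By Mecke's formula and Lemma \ref{fourth}, the sum $\sum_y|\xi_y|^2\,\#\{y'\in\cP:|x_y-x_{y'}|\le4\}$ has finite expectation. Hence $g$ is almost surely continuous on $H^1_\sigma$.

Let $\psi\in H^1_\sigma$ have compact support. Then \eqref{Gy} and \eqref{path} give
\begin{align*}
(\nabla u_1,\nabla\psi)+(M_0u_1,\psi)&=-\sum_{y\in\cP}\Theta_yU[y]\cdot\psi[y]+\int\Theta_yU[y]\cdot\psi[y]\,\mu(\mathrm dy),\\
(\nabla u_2,\nabla\psi)+(M_0u_2,\psi)&=-\sum_{y\in\cP}\Theta_yu_1^{-y}[y]\cdot\psi[y]+\int\Theta_yu_1[y]\cdot\psi[y]\,\mu(\mathrm dy).
\end{align*}
We add these identities to \eqref{eff} and use density. Almost surely, for all $\psi\in H^1_\sigma$,
\begin{equation}\label{eq}
(\nabla\bar u,\nabla\psi)=(f,\psi)-g(\psi)+\rho(\psi),
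\end{equation}
where
\begin{equation}\label{rho}
\rho(\psi)=\fd(w,\psi)+n\,\fc(u_1,\psi)+(h,\psi),\qquad h=-M_2U+(M_1-M_0)u_1-M_0u_2 .
\end{equation}
By Lemma \ref{mean} and \eqref{second}, there is a random variable $R$ such that
\begin{equation}\label{res}
|\rho(\psi)-(h,\psi)|\le R\|\nabla\psi\|,\qquad \EE R^2\lesssim\cE,\qquad \EE\|h\|^2\lesssim n^3b^2 .
\end{equation}

To see how far $\bar u$ is from vanishing on a grain, we add a point $y$ to $\cP$. By \eqref{add},
\[
\bar u^{+y}=w-G_yw[y]+u_2+d_y,\qquad d_y=I_1\big(G_{y_1}A(y_1,y)U[y]\big).
\]
With $E_y$ from Lemma \ref{kern}(ii), this becomes
\begin{equation}\label{palm}
\bar u^{+y}-(I-\Phi_y)\Theta_yw[y]=\big(w-\cR_y^{-1}w[y]\big)-E_yw[y]+u_2+d_y .
\end{equation}
The field $(I-\Phi_y)\Theta_yw[y]$ vanishes on the grain $x_y+S_y$.

\begin{prop}[Stability]\label{prop1}
There is a random field $\beta\in H^1_\sigma$ such that $v=\bar u-\beta$ vanishes on every grain of $\cP$, and
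\[
\EE\|\beta\|^2_{H^1}+\EE\|\nabla(u-v)\|^2\lesssim\cE .
\]
\end{prop}

\begin{proof}
Join two points of $\cP$ if their centres are at distance at most $4$, and call the connected components \emph{clusters}. For each cluster $C$ we construct a solenoidal field $\beta_C$ that equals $\bar u$ on the grains of $C$ and is supported in $\bigcup_{y\in C}\overline{B_2(x_y)}$. These supports are disjoint, and we set $\beta=\sum_C\beta_C$.

\smallskip
\textbf{Step 1: Isolated grains.}
If $C=\{y\}$, let $\beta_C$ be the result of applying $\cX$, centred at $x_y$, to $\bar u-(I-\Phi_y)\Theta_y\xi_y$. By Mecke's formula, it suffices to estimate the right-hand side of \eqref{palm} in the norm $\|\cdot\|_{(x_y)}$. The map $w\mapsto w-\cR_y^{-1}w[y]$ annihilates constants, so
\[
\|w-\cR_y^{-1}w[y]\|_{(x_y)}\lesssim\|\nabla w\|_{L^2(B_2(x_y))}.
\]
Moreover, $\EE\|d_y\|^2_{(x_y)}\lesssim n|U[y]|^2\int a^4$. Using Lemma \ref{kern}(ii) and \eqref{second}, we conclude that
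\[
\EE\sum_{\#C=1}\|\beta_C\|^2_{H^1}\lesssim n\,\EE\|\nabla w\|^2+n^3\,\EE\|w\|^2_{H^1}+n\,\EE\|u_2\|^2_{H^1}+n^2b^2\lesssim\cE .
\]

\textbf{Step 2: Larger clusters.}
Let $m=\#C\ge2$, and let $y\in C$ have the lexicographically first centre. On $B_1$, every solenoidal $H^1$ field has a vector potential in $H^2$ that depends on it linearly and boundedly \cite{CMc}. By scaling, $\bar u=\curl\mathcal A$ in $B_{4m}(x_y)$, with
\[
\|\mathcal A\|_{H^2(B_{4m}(x_y))}\lesssim m^2\|\bar u\|_{H^1(B_{4m}(x_y))}.
\]
Let $\zeta$ be the indicator function of $\bigcup_{y'\in C}B_{3/2}(x_{y'})$, mollified at scale $1/4$, and set $\beta_C=\curl(\zeta\mathcal A)$. Then
\[
\|\beta_C\|^2_{H^1}\lesssim\sum_{x'\in\mathbb Z^3}m^4\,\mathbf 1_{\{|x'|\le4m+2\}}\,\|\bar u\|^2_{(x_y+x')} .
\]

The point $y$ has a neighbour $y'$ with $|x_y-x_{y'}|\le4$, and we apply Mecke's formula to the pair $(y,y')$. In $\cP\cup\{y,y'\}$, the size of their cluster is dominated by the total progeny of a branching process with two ancestors and Poisson offspring of mean $n|B_4|$. For small $n$ it has uniform exponential tails. The weight $m^4\mathbf 1_{\{|x'|\le4m+2\}}$ therefore has $L^2(\mathbb P)$ norm $O(e^{-c|x'|})$. The Cauchy--Schwarz inequality and Lemma \ref{fourth} give
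\[
\EE\sum_{\#C\ge2}\|\beta_C\|^2_{H^1}\lesssim n^2b^2\le\cE .
\]
The exponential tails also show that all clusters are finite. In particular $v\in\cV_0$.

\smallskip
\textbf{Step 3: The error.}
For $z\in\cV_0$, equation \eqref{eq} gives
\begin{equation}\label{err}
(\nabla(u-v),\nabla z)=g(z)-\rho(z)+(\nabla\beta,\nabla z).
\end{equation}
We bound each term by $X\|\nabla z\|$, where $X$ does not depend on $z$ and $\EE X^2\lesssim\cE$. For the last term, and for $\rho(z)-(h,z)$, this is already known.

For $(h,z)$ we use \eqref{dual}. Write $W_Q=1+(W_Q-1)$. For the first part we use \eqref{res}. For the second we use the Cauchy--Schwarz inequality, \eqref{WN}, Lemma \ref{fourth} with $Y=\emptyset$, and the bound $|h|\lesssim n(|u_0|+|u_1|+|u_2|)$. We obtain
\[
n^{-1}\,\EE\sum_QW_Q\|h\|^2_{L^2(Q)}\lesssim n^{-1}\big(n^3b^2+n\cdot n^2b^2\big)\lesssim\cE .
\]

By \eqref{force}, only exceptional points contribute to $g(z)$. If $x_y\in Q$, Sobolev's inequality on $Q^*$ gives
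\[
|z[y]|\lesssim\|\nabla z\|_{L^2(Q^*)}+\|z\|_{L^6(Q^*)}\lesssim\|\nabla z\|_{L^2(Q^*)}+\sqrt n\,\|z\|_{L^2(Q^*)} .
\]
Let $Q(y)$ be the cube containing $x_y$. From \eqref{wp} we deduce
\[
|g(z)|\lesssim X\|\nabla z\|,\qquad X^2=\sum_{y\in\cP_{\rm ex}}W_{Q(y)}N_{Q(y)}|\xi_y|^2 .
\]
An exceptional point has a label below $\Lambda n$ or a neighbour within distance $4$. We use Mecke's formula for one point in the first case and for two points in the second. In both cases the intensity is $O(n^2)$ per unit volume, and $W_QN_Q$ is bounded in $L^2(\mathbb P)$ by \eqref{WN}. Lemma \ref{fourth} now yields $\EE X^2\lesssim n^2b^2\le\cE$.

Since $\cV_0$ is dense in $\cV$ and $u-v\in\cV$, the proposition follows from \eqref{err}.
\end{proof}

It remains to compute two expectations. The logarithm in \eqref{M} comes from the second one.

\begin{prop}[Energy]\label{prop2}
We have
\[
\EE\rho(\bar u)=-(M_2U,U)+O(\cE)\qquad\text{and}\qquad \EE g(\bar u)=(M_2U,U)+O(\cE).
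\]
\end{prop}

\begin{proof}
\textbf{Step 1: The residual.}
By \eqref{rho} and the orthogonality of $u_0$, $u_1$ and $u_2$,
\[
\EE\rho(\bar u)+(M_2U,U)=\fd(U,U)+\EE\Big[\fd(u_1,u_1)+n\,\fc(u_1,u_1)+\big((M_1-M_0)u_1,u_1\big)-(M_0u_2,u_2)\Big].
\]
The isometry property and Lemma \ref{kern}(iv) give
\[
|\EE\,\fc(u_1,u_1)|\lesssim\int|U[y]|^2\mu(\mathrm dy)\lesssim nb^2.
\]
The other terms are $O(\cE)$ by Lemma \ref{mean} and \eqref{second}, because $|M_1-M_0|\lesssim n^{3/2}$ and $|M_0|\lesssim n$.

\smallskip
\textbf{Step 2: The work of the forces.}
We apply the functional $\psi\mapsto\psi[y]$ to \eqref{palm}. By \eqref{force}, it annihilates both $(I-\Phi_y)\Theta_yw[y]$ and $w-\cR_y^{-1}w[y]$. Mecke's formula therefore gives
\[
\EE g(\bar u)=\int\EE\Big[\Theta_yw[y]\cdot\big(-(E_yw[y])[y]+u_2[y]+d_y[y]\big)\Big]\mu(\mathrm dy).
\]
The first term is $O(n^2b^2)$ by Lemma \ref{kern}(ii). The second vanishes by orthogonality. In the third only $u_1$ contributes to $w$, and we find
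\begin{equation}\label{triple}
\EE g(\bar u)=-\iint\Theta_yA(y,y')U[y']\cdot A(y,y')A(y',y)U[y]\ \mu(\mathrm dy)\,\mu(\mathrm dy')+O(\cE).
\end{equation}

We simplify this integral in three stages, each time using Young's inequality and \eqref{aint}. Write $x=x_y-x_{y'}$.

First, the region $|x|<10$ contributes $O(n^2b^2)$. In its complement we replace $A(y,y')$ by $\cR_yG(x)$, $A(y',y)$ by $\cR_{y'}G(x)$, and $\Theta_y$ by $\cR_y^{-1}$. By Lemma \ref{kern}(iii), the error is at most a constant times
\[
n^2b^2\int_{|x|\ge10}(|x|^{-1}+\sqrt n)\,a^3\dd x\lesssim n^2b^2 .
\]

Second, let $\bar U(x)$ be the average of $U$ over $B_1(x)$. Then
\[
|U[y]-\cR_y\bar U(x_y)|\lesssim\|\nabla U\|_{L^2(B_2(x_y))},\qquad \|\bar U-U\|\lesssim\|\nabla U\|.
\]
Replacing $U[y]$ by $\cR_yU(x_y)$, and likewise for $y'$, thus costs $O(n^2|\log n|\,b\|\nabla U\|)$.

Third, $\|U(\cdot-x)-U\|\le|x|\|\nabla U\|$. Replacing $U(x_{y'})$ by $U(x_y)$ thus costs $O(n^{3/2}b\|\nabla U\|)$.

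All these errors are $O(n\|\nabla U\|^2+n^2b^2)=O(\cE)$. We arrive at
\[
\EE g(\bar u)=-n^2(TU,U)+O(\cE),\qquad T=\int_{|x|\ge10}\iint\cR_{S'}G\,\cR_S\,G\,\cR_{S'}G\,\cR_S\ \nu(\mathrm dS)\,\nu(\mathrm dS')\dd x .
\]
The region $|x|>n^{-1/2}$ contributes $O(1)$ to $T$. In the remaining region we replace $G$ by $\Phi$, at a cost of order $\sqrt n\int_{|x|<n^{-1/2}}|x|^{-2}\dd x\lesssim1$. As $\Phi$ is homogeneous of degree $-1$,
\[
T=\log(n^{-1/2})\,\sB+O(1).
\]
Hence $-n^2T=M_2+O(n^2)$, which proves the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $J(\psi)=2(f,\psi)-\|\nabla\psi\|^2$. Since $v\in\cV$, the equation for $u$ gives
\[
(f,u)=J(v)+\|\nabla(u-v)\|^2 .
\]
We test \eqref{eq} with $\bar u$ and with $\beta$, to obtain
\[
J(\bar u)=(f,\bar u)+g(\bar u)-\rho(\bar u),\qquad J(v)=J(\bar u)-2g(\beta)+2\rho(\beta)-\|\nabla\beta\|^2 .
\]
The field $v$ vanishes on every grain of $\cP$, so $g(\beta)=g(\bar u)$. Therefore
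\begin{equation}\label{PS}
(f,u)=(f,\bar u)-g(\bar u)-\rho(\bar u)+2\rho(\beta)-\|\nabla\beta\|^2+\|\nabla(u-v)\|^2 .
\end{equation}
We take expectations. The first term on the right gives $(f,U)$. The next two cancel up to $O(\cE)$ by Proposition \ref{prop2}. The last three are $O(\cE)$ by Proposition \ref{prop1} and \eqref{res}. Thus
\begin{equation}\label{quad}
|(f,\EE u-U)|\lesssim n\en{U}^2 .
\end{equation}

Let $u'$ and $U'$ correspond to a second force $f'$. The bilinear form
\[
(f',\EE u-U)=\EE(\nabla u',\nabla u)-\fa(U',U)
\]
is symmetric in $f$ and $f'$. Polarization of \eqref{quad} therefore gives
\[
|\fa(U',\EE u-U)|=|(f',\EE u-U)|\lesssim n\en{U}\,\en{U'} .
\]
The fields $U'$ are dense in $H^1_\sigma$, since a field that is $\fa$-orthogonal to all of them is $L^2$-orthogonal to every $f'$. Letting $U'$ tend to $\EE u-U$ proves \eqref{mainest}.
\end{proof}

\begin{rmk}[Screening]
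The proof also describes the fluctuations. Proposition \ref{prop1} and \eqref{second} give
\[
\EE\|\nabla(u-U-u_1)\|^2\lesssim n\|\nabla U\|^2+n^{3/2}\|U\|^2 .
\]
So $u-U$ is, to leading order, the centred superposition $u_1$ of the screened flows around the individual grains.
\end{rmk}

\section{Application to randomly perforated domains}\label{sec:appl}

\subsection{Overlapping and hard-core arrays}

\begin{prop}\label{models}
For small $n$, the following arrays can be realized as admissible sets with $\Lambda=|B_2|$:
\begin{enumerate}[label=\rm(\alph*),itemsep=0pt]
\item the union of all grains of $\cP$;
\item the Mat\'ern hard-core thinnings of $\cP$, and random sequential adsorption of the grains of $\cP$;
\item the hard-core Gibbs process with activity $n$.
\end{enumerate}
\end{prop}

\begin{proof}
In (a) and (b), a grain that meets no other grain is always kept.

For (c) we use the construction of Ferrari, Fern\'andez and Garcia \cite{FFG}. Grains are born at rate $n\dd x\,\nu(\mathrm dS)$ at all times $t\in\RR$, and have independent exponential lifetimes of mean one. A newborn grain is kept if it meets no kept grain that is then alive. For small $n$ this rule determines the kept grains uniquely, and those alive at time $0$ have the Gibbs distribution.

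All grains alive at time $0$, kept or not, form the Poisson process of centres and grains. Suppose that one of them has no other centre of this process within distance $4$. It can be rejected only if, at its birth, some grain that dies before time $0$ was alive with centre within distance $2$. Given the grains alive at time $0$ and their ages, these events depend on disjoint parts of an independent Poisson process. They are therefore independent, and each has probability at most $n|B_2|$. On an enlarged probability space we can thus choose independent uniform labels such that each of these events implies $\omega_y<n|B_2|$.
\end{proof}

In each case the density of the retained grains is $n+O(n^2)$. Using it in place of $n$ changes $\sM$ by $O(n^2)$, which does not affect \eqref{mainest}.

Now let the grains be centred balls with random radii $r\in[r_0,1]$. Then $\fc=0$ and $\cR=6\pi rI$. The average of $\Pi_\theta$ over the sphere is $\frac23I$, and $\Phi(\theta)^3=(8\pi)^{-3}(I+7\theta\otimes\theta)$. Hence
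\[
\sG=\frac{\sqrt{6\pi\langle r\rangle}}{6\pi}\,I,\qquad \sB=(6\pi)^4\langle r^2\rangle^2\,\frac{4\pi}{(8\pi)^3}\cdot\frac{10}3\,I=\frac{135}4\pi^2\langle r^2\rangle^2I .
\]
It follows that $\sM=m(n)I$, where
\begin{equation}\label{balls}
m(n)=6\pi n\langle r\rangle+(6\pi n)^{3/2}\langle r\rangle^{1/2}\langle r^2\rangle+\frac{135}8\pi^2\langle r^2\rangle^2\,n^2\log n .
\end{equation}
For unit balls $\phi=\frac43\pi n+O(n^2)$, and \eqref{balls} is \eqref{BC} with $a=1$.

\subsection{Darcy's law at fixed volume fraction}

Fix $n\le n_0$ and an admissible set $\cO$. Let $u_\eps$ be the Stokes velocity in $\RR^3\setminus\eps\cO$ with force $f$. For a symmetric positive definite matrix $M$, let $U_M\in L^2$ solve Darcy's law
\[
MU_M+\nabla P=f,\qquad \dv U_M=0 .
\]

\begin{cor}\label{darcy}
For every $f\in L^2(\RR^3;\RR^3)$,
\[
\limsup_{\eps\to0}\|\eps^{-2}\EE u_\eps-U_{\sM}\|\lesssim n\|U_{\sM}\| .
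\]
In particular, suppose that Darcy's law holds with permeability $K$, in the sense that $\eps^{-2}\EE u_\eps\rightharpoonup U_{K^{-1}}$ in $L^2$ for every $f$. Then
\[
K^{-1}=n\langle\cR\rangle+n^{3/2}\langle\cR\,\sG\,\cR\rangle+\tfrac12n^2\log n\;\sB+O(n^2).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the field $\eps^{-2}u_\eps(\eps\,\cdot)$, whose force is $f(\eps\,\cdot)$. This gives
\[
\|\eps^{-2}\EE u_\eps-U_\eps\|^2\lesssim n\big(\eps^2\|\nabla U_\eps\|^2+n\|U_\eps\|^2\big),
\]
where $U_\eps\in H^1_\sigma$ solves
\[
\eps^2(\nabla U_\eps,\nabla\psi)+(\sM U_\eps,\psi)+\eps n\,\fc(U_\eps,\psi)=(f,\psi)\qquad\text{for all }\psi\in H^1_\sigma .
\]
By dominated convergence in Fourier space, $U_\eps\to U_{\sM}$ and $\eps\nabla U_\eps\to0$ in $L^2$. This proves the first claim.

If Darcy's law holds, then $\|U_{K^{-1}}-U_{\sM}\|\lesssim\|f\|$ for all $f$. Hence, on each plane $\theta^\perp$, the inverses of $\Pi_\theta K^{-1}\Pi_\theta$ and $\Pi_\theta\sM\Pi_\theta$ differ by $O(1)$. The second inverse is comparable to $n^{-1}$, so $\Pi_\theta(K^{-1}-\sM)\Pi_\theta=O(n^2)$ for all $\theta$. Since $K^{-1}-\sM$ is symmetric, the second claim follows.
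\end{proof}

\subsection{Holes of size $\eps^\alpha$}

We finally return to the domains \eqref{dom}, with radii in $[r_0,1]$. Dilation by $\eps^{-\alpha}$ turns their holes into the array of Proposition \ref{models}(a) with $n=\lambda\eps^{3\alpha-3}$. Theorem \ref{main} and \eqref{balls} then give the following statement.

\begin{cor}
Let $\alpha>1$, and let $\eps$ be so small that $n=\lambda\eps^{3\alpha-3}\le n_0$. Let $u_\eps$ solve \eqref{stokes}, and let $U_\eps$ solve \eqref{brinkman} with $m=m_\eps:=\eps^{-2\alpha}m(n)$. Then
\[
\|\nabla(\EE u_\eps-U_\eps)\|^2+m_\eps\|\EE u_\eps-U_\eps\|^2\lesssim n^2\big(\|\nabla U_\eps\|^2+m_\eps\|U_\eps\|^2\big).
\]
In the critical case $\alpha=3$, this yields $\|\EE u_\eps-U_\eps\|_{H^1}\le C(\lambda,r_0)\,\eps^6\|f\|$, where
\[
m_\eps=6\pi\lambda\langle r\rangle+(6\pi\lambda)^{3/2}\langle r\rangle^{1/2}\langle r^2\rangle\,\eps^3+\frac{135}8\pi^2\lambda^2\langle r^2\rangle^2\,\eps^6\log(\lambda\eps^6).
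\]
\end{cor}

\end{document}
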